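\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\1}{\mathbf 1}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\cp}{cap}

\title{Minimal spanning forests of Gaussian free fields\\ below and above dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of trees in the minimal spanning forest of $\Z^d$ whose edge weights come from the Gaussian free field on the metric graph, for every $d\ge3$ other than $d=6$. The forest is a single tree for $d=3,4,5$ and has infinitely many trees for $d\ge 7$. For these weights the critical dimension is therefore six, the value that Jackson and Read predicted for independent weights, and not eight. The proofs follow harmonic averages of the field along invasion percolation, building on an exploration argument of Ding and Li.
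\end{abstract}

\section{Introduction}

Fix $d\ge3$ and turn $\Z^d$ into a metric graph by replacing each edge with an interval of length one. Let $G(u,v)$ be $1/(2d)$ times the expected number of visits to $v$ of a simple random walk from $u$. The Gaussian free field (GFF) $\phi$ is the centered Gaussian process with covariance $G$ on $\Z^d$, extended to the edges by conditionally independent standard Brownian bridges. The \emph{height} of an edge $e$ is
$$w(e)=\min_{p\in e}\phi(p).$$
Thus $\{e:w(e)>\ell\}$ is level-set percolation on the metric graph at level $\ell$. Almost surely the heights are distinct, and no minimum is attained at an endpoint.

We say that an edge \emph{leaves} $U\subset\Z^d$ if exactly one of its endpoints is in $U$. The \emph{invasion} from $x\in\Z^d$ starts with $V_0=\{x\}$. Given $V_n$, let $e_{n+1}$ be the highest edge leaving $V_n$, put $w_n=w(e_{n+1})$, and obtain $V_{n+1}$ by adding the other endpoint of $e_{n+1}$. We write $V_n^x$, and so on, when the starting point matters. Let $\mathfrak F$ be the set of edges used by at least one invasion. This is the wired minimal spanning forest for the weights $-w(e)$, and two vertices $x,y$ lie in the same tree of $\mathfrak F$ if and only if $V^x_\infty\cap V^y_\infty\ne\emptyset$. Both facts hold for any distinct weights \cite[Section 3]{LPS06}.

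\begin{theorem}\label{thm-low}
For $d\in\{3,4,5\}$, the forest $\mathfrak F$ is almost surely a single tree.
\end{theorem}

\begin{theorem}\label{thm-high}
For $d\ge7$ there is $C=C(d)$ such that for all $x\ne y$,
$$\P(x\text{ and }y\text{ lie in the same tree of }\mathfrak F)\le C|x-y|^{-1/200}.$$
In particular, $\mathfrak F$ almost surely has infinitely many trees.
\end{theorem}

\begin{remark}
We do not settle the case $d=6$, and we have not optimized the exponent $1/200$. Our weights are strongly dependent, and we prove nothing about independent weights.
\end{remark}

\subsection{Background and related works}

Pemantle \cite{Pem91} proved that the uniform spanning forest of $\Z^d$ is connected if and only if $d\le4$. The corresponding question for the minimal spanning forest was raised by Newman and Stein \cite{NS96}, who showed that the number of trees governs the number of ground states of a highly disordered spin glass; see also \cite{LPS06}. For independent weights the forest is connected in $\Z^2$ \cite{CCN85,AM94} and in slabs \cite{NTW17}. Higher dimensions are the subject of two competing predictions. Invasion clusters should be four-dimensional when $d$ is large, and this led Newman and Stein to propose eight as the critical dimension. Jackson and Read \cite{JR10} argued for six. We are not aware of an earlier proof of such a transition for any natural law of weights on $\Z^d$. Theorems~\ref{thm-low} and \ref{thm-high} give one, and they include the dimensions $7$ and $8$ on which the predictions differ.

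Level-set percolation on the metric graph was introduced by Lupu \cite{Lupu16} and is critical at level $0$. Its critical clusters are now well understood. One-arm exponents were obtained in \cite{DW20,CD23,CD24,DPR24}, the incipient infinite cluster in \cite{CDiic}, and scaling limits and fractal dimensions are studied in \cite{CD26,DPR26}. An invasion, however, passes through infinitely many clusters at different supercritical levels, so it is not described by results at any one level. Closest to our setting is the work of Lupu and Werner \cite{LW18}, who computed the law of the highest level at which two sets are connected.

\subsection{Discussion of the main proof ingredients}

We first fix notation. Constants $c,C$ depend only on $d$. We write $B(z,r)$ for the cube of radius $\lfloor r\rfloor$ around $z$, with its edges, $\partial B(z,r)$ for its boundary vertices, and $B(r)=B(0,r)$. All compact sets have finitely many components. Let $W$ be Brownian motion on the metric graph, with law $P_z$, and let $\tau_K$ be its hitting time of $K$. Let $G_K$ be the Green's function killed on $K$, let $\pi_K$ be the equilibrium measure, and let $\cp K$ be its total mass. Thus $G\pi_K(z)=P_z(\tau_K<\infty)$. For distinct boundary points $p,q$ of $K$, the excursion kernel $H_K(p,q)$ is the sum of the outward derivatives of $P_\cdot(W_{\tau_K}=q)$ at $p$. A \emph{GFF with boundary values $g$ on $K$} is the sum of a centered Gaussian field with covariance $G_K$ and the harmonic extension $E_\cdot[g(W_{\tau_K});\tau_K<\infty]$.

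\medskip
\noindent{\bf Harmonic averages on explored sets.} Our main tool is the idea of Ding and Li \cite{DL18}, which has a precursor in \cite{BLM87}. One explores the field up to a random set on whose boundary the field is at most $\ell$, apart from a part of small harmonic measure. By the Markov property, the harmonic average over this set is the conditional mean of a Gaussian observable, so it cannot be too negative. Ding and Li used this to find short crossings of planar level sets. The martingale form of the argument appears in \cite{LW18,DW20}, and its relation to capacity and to changes of level in \cite{DPR23}.

Here we apply it to the invasion. When the invasion crosses an edge of height $\ell<0$, its whole boundary lies at or below $\ell$. It follows that an invasion of capacity $T$ stays above a level of order $-T^{-1/2}$. For $d\ge7$ we then vary the observable, letting it depend on a second invasion, and show that two invasions have far fewer than $T^{1/2}$ points of contact. Each contact joins them with probability of order at most $T^{-1/2}$, up to logarithms, so they tend to stay apart.

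\medskip
\noindent{\bf Isomorphism theory.} For $d\le5$ we need two known descriptions of a GFF $\psi$ with boundary values $g\ge0$ on a compact set $K$.

\begin{theorem}\label{thm-iso}
\begin{enumerate}
\item[(a)] {\rm(\cite[Proposition 2.1]{Lupu16}, \cite[Section 2]{ALS20})} Take a loop soup of intensity $1/2$ in the complement of $K$. Take also an independent Poisson process of excursions from $K$ to $K$, where the excursion measure from $p$ to $q$ has weight $\frac12g(p)g(q)$. Off $K$, the field $\psi^2/2$ can be realized as their total occupation field, in such a way that the sign clusters of $\psi$ are the clusters of loops and excursions.
\item[(b)] {\rm(\cite[(18)]{LW18})} Suppose that $K$ is the disjoint union of compact sets $F$ and $F'$, and that $F'$ separates $F$ from infinity. The probability that $F$ is connected to $F'$ in $\{\psi>0\}$ is at most $1-\exp\big(-2\sum_{p\in F,q\in F'}H_K(p,q)g(p)g(q)\big)$.
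\end{enumerate}
\end{theorem}
With nonzero boundary values, part (a) is stated in \cite{ALS20} for finite graphs. The version above follows by exhausting $\Z^d$ with cubes.

\medskip
\noindent{\bf A one-arm estimate.} The assumption $d<6$ enters through the following bound.

\begin{theorem}[{\cite[Theorem 1.1]{CD24}; see also \cite{DPR24} for $d=3$}]\label{thm-arm}
For $d\in\{3,4,5\}$ and $N\ge1$, the probability that $0$ is connected to $\partial B(N)$ in $\{\phi\ge0\}$ is at most $CN^{-(d-2)/2}$.
\end{theorem}
We deduce that an invasion of capacity $T$ has diameter $O(T^{1/(d-2)})$. Two invasions then have, at each scale, a uniformly positive chance of being joined by a finite cluster, and both must fill that cluster before they go on.

\subsection{Open problems}

\begin{question}
Is $\mathfrak F$ connected for $d=6$? We expect that it is.
\end{question}
\begin{question}
For $d\ge7$, is the probability in Theorem~\ref{thm-high} of order $|x-y|^{6-d}$?
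\end{question}
\begin{question}
Do the theorems hold for the discrete GFF, with the height of an edge taken to be the smaller of its two endpoint values?
\end{question}

\section{Invasion for Gaussian free fields}

We use the following standard facts (see \cite{LL10}) without comment. We have $G(u,v)\asymp(1+|u-v|)^{2-d}$ and $\cp B(r)\asymp r^{d-2}$. If $K\subset K'$, then $\pi_{K'}\le\pi_K$ on $K$. For a finite nonempty $U\subset\Z^d$ we have $\pi_U\le2d$, $\cp U\ge1$ and $\cp U\ge c|U|^{1-2/d}$. Let $U^+$ be the union of the closed edges that touch $U$. From any point of $U^+$, the process $W$ hits $U$ with probability at least $1/(2d)$. Hence
\begin{equation}\label{eq-plus}
P_z(\tau_{U^+}<\infty)\le2d\,P_z(\tau_U<\infty),\qquad \cp U^+\le2d\cp U.
\end{equation}

\subsection{Capacity estimate: a warm up argument}

A random compact set $K$ is a \emph{stopping set} if $\{K\subset O\}$ is determined by $\phi|_O$ for every open $O$. Let $\F_K$ be generated by $K$ and $\phi|_K$. The strong Markov property \cite[Section 3]{Lupu16} says that, given $\F_K$, the field is a GFF with boundary values $\phi|_K$ on $K$. Let $\h_K$ be its conditional mean, and put $M_K=\int\phi\,d\pi_K$.

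\begin{lemma}\label{lem-mart}
Let $K^*$ be a stopping set, possibly empty. Let $f$ be a finitely supported function on $\Z^d$ and let $s\in\mathbb R$, $q>0$, all $\F_{K^*}$-measurable. For a stopping set $K\supset K^*$ put
$$X_K=\sum_zf(z)(\h_K-\h_{K^*})(z),\qquad Q_K=\sum_{z,z'}f(z)f(z')(G_{K^*}-G_K)(z,z').$$
Then $\exp(sX_K-s^2Q_K/2)$ is a martingale of mean one along any increasing sequence of such sets. For any countable family of such sets, increasing along a deterministic total order, and any $u>0$,
\begin{equation}\label{eq-max}
\P\big(Q_K\le q\text{ and }|X_K|\ge u\sqrt q\text{ for some $K$ in the family}\big)\le2e^{-u^2/2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Y=\sum_zf(z)(\phi-\h_{K^*})(z)$ and $\sigma^2=\mathrm{Var}(Y\mid\F_{K^*})$. Given $\F_K$, the variable $Y$ is Gaussian with mean $X_K$ and variance $\sigma^2-Q_K$. So $\exp(sX_K-s^2Q_K/2)=\E[\exp(sY-s^2\sigma^2/2)\mid\F_K]$. For \eqref{eq-max}, apply Doob's inequality with $s=\pm u/\sqrt q$ to finite subfamilies and pass to the limit.
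\end{proof}

If $K$ lies inside a deterministic cube $B$ and $f=\pi_B$, then $Gf=1$ on $B$, and so
\begin{equation}\label{eq-cap}
X_K=M_K-M_{K^*},\qquad Q_K=\cp K-\cp K^*.
\end{equation}
Let $\P_s$ be the law of $\phi+s$. For such $K$, the Cameron--Martin formula and the same computation give $d\P_s/d\P=\exp(sM_K-s^2\cp K/2)$ on $\F_K$. Equivalently,
\begin{equation}\label{eq-CM}
\frac{d\P}{d\P_{-a}}\Big|_{\F_K}=\exp\Big(a\int(\phi+a)\,d\pi_K-\frac{a^2}2\cp K\Big).
\end{equation}

For a field $\psi$, let $\cC(K,\psi)$ be the closure of the union of $K$ and the components of $\{\psi>0\}$ that meet $K$. For $K\subset B(n)$, define $\cC_n(K,\psi)$ in the same way with $\{\psi>0\}\cap B(n)$. The next lemma shows the method in its simplest form. It is a variant of estimates in \cite{DW20,DPR23}.

\begin{lemma}\label{lem-cap}
Let $\psi$ be a GFF with boundary values $g$ on $K$, and let $m=\int g^+d\pi_K$. Write $\cC=\cC(K,\psi)$ and $\cC_n=\cC_n(K,\psi)$. Then
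\begin{equation}\label{eq-drop}
\int\psi\,d\pi_{\cC_n}-\int\psi\,d\pi_K\ge-m,
\end{equation}
and $\P(\cp\cC-\cp K\ge L)\le3m/\sqrt L$ for every $L>0$. In particular, $\cC$ is almost surely compact.
\end{lemma}
\begin{proof}
We have $\psi\ge0$ on $\cC_n\setminus K$ and $\pi_{\cC_n}\le\pi_K$ on $K$. Hence $\int\psi\,d\pi_{\cC_n}\ge-\int g^-d\pi_K$, which is \eqref{eq-drop}. Lemma~\ref{lem-mart} with \eqref{eq-cap} and $s=-L^{-1/2}$ now gives
$$\E\exp\big(-(\cp\cC_n-\cp K)/(2L)\big)\ge e^{-m/\sqrt L}.$$
Let $n\to\infty$. The probability in question is then at most $(1-e^{-m/\sqrt L})/(1-e^{-1/2})\le3m/\sqrt L$. An unbounded connected set has infinite capacity, so $\cC$ is compact.
\end{proof}

\subsection{Heights along the invasion}

We realize the invasion from $x$ through stopping sets. For an edge $e$ leaving $V_k$, let $I_k(e,\ell)$ be the closed segment of $e$ from its endpoint in $V_k$ to the first point where $\phi\le\ell$. If there is no such point, let it be all of $e$. Set $K_0=\{x\}$ and
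$$K_{n+1}=K_n\cup e_{n+1}\cup\bigcup_{e\text{ leaving }V_n}I_n(e,w_n).$$
For rational $\ell$, let $K_{n,\ell}$ be the union of $K_n$ and all the $I_n(e,\ell)$ if $\ell>w_n$, and let $K_{n,\ell}=K_{n+1}$ otherwise. In words, we lower a level and follow each edge leaving $V_n$ until the field drops to that level, stopping when one edge has been crossed. The $K_{n,\ell}$ are therefore stopping sets. They increase as $\ell$ decreases and as $n$ increases, and $K_{n,\ell}=K_n$ for large $\ell$. By construction:
\begin{itemize}
\item[(K1)] $K_n$ is connected, its vertex set is $V_n$, and $K_{n+1}\subset V_n^+$.
\item[(K2)] $\phi\ge w_n$ on $K_{n+1}\setminus K_n$.
\item[(K3)] If $\ell>w_n$, then $K_{n,\ell}$ meets each edge $e$ leaving $V_n$ in an initial segment. This segment contains no minimizer of $\phi|_e$, and $\phi\le\ell$ at its far end.
\end{itemize}
By (K1) and (K3), $K^x_n$ and $K^y_{n'}$ are disjoint whenever $V^x_n$ and $V^y_{n'}$ are.

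We measure time by capacity. For $t\ge1$ put $n(t)=\min\{n:\cp V_n\ge t\}$, $V(t)=V_{n(t)}$ and $K(t)=K_{n(t)}$. Then $K(t)$ is a stopping set, $K(1)=\{x\}$, and
$$t\le\cp K(t)\le2dt,\qquad n(t)\le Ct^{d/(d-2)}.$$
Define $Z(t)=\sup\{|M_{K_{n,\ell}}|:\cp K_{n,\ell}\le2dt\}$.

\begin{prop}\label{prop-height}
For $t\ge1$ and $u>0$ we have $\P(Z(t)\ge u\sqrt t)\le2e^{-cu^2}$. Moreover, $\phi(x)\ge-Z(1)$, and for $1\le t<t'$,
$$w_n\ge-Z(t')/t\quad\text{for }n(t)\le n<n(t'),\qquad \phi\ge-Z(t')/t\quad\text{on }K(t')\setminus K(t).$$
\end{prop}
\begin{proof}
The tail bound is \eqref{eq-max} with \eqref{eq-cap}. Next, $|\phi(x)|\le|M_{K_0}|\le Z(1)$. Suppose that $n(t)\le n<n(t')$ and $w_n<\ell<0$. By (K3), the equilibrium measure of $K_{n,\ell}$ is carried by points where $\phi\le\ell$. So $M_{K_{n,\ell}}\le\ell\cp K_{n,\ell}\le\ell t$. Since $K_{n,\ell}\subset K(t')$, this gives $|\ell|\le Z(t')/t$. Let $\ell\downarrow w_n$, and then use (K2).
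\end{proof}

\section{Invasion in dimensions three, four and five}

Throughout this section $d\in\{3,4,5\}$.

\subsection{The diameter of the invasion}

We first extend Theorem~\ref{thm-arm} from a point to a set with given boundary values. The device of exploring negative clusters from the outside and then applying Theorem~\ref{thm-iso}(b) is taken from \cite{CD24}.

\begin{lemma}\label{lem-exit}
Let $N\ge1$ be an integer, let $\psi$ be a GFF with boundary values $g$ on $K\subset B(N)$, and let $m=\int g^+d\pi_K$. The probability that $K$ is connected to $\partial B(4N)$ in $\{\psi>0\}$ is at most $CmN^{-(d-2)/2}$.
\end{lemma}
\begin{proof}
The field increases with $g$, so we may assume that $g>0$. We may also assume that $m\le N^{(d-2)/2}$. Put $S=\partial B(4N)$ and $S'=\partial B(2N)$. Write $\leftrightarrow$ for connection through points where the field is positive.

Let $\cN$ be the closure of the union of $S$ and the components of $\{\psi<0\}\cap B(4N)$ that meet $S$. This stopping set is disjoint from $K$. Seen from $B(4N)\setminus\cN$, its boundary values are nonnegative and vanish off $S$. Put $U(z)=E_z[\psi^+(W_{\tau_\cN});\tau_\cN<\tau_K]$. We apply Theorem~\ref{thm-iso}(b), and then the Markov property of $W$ at its first visit to $S'$, to get
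$$\P(K\leftrightarrow S\mid\F_\cN)\le2\sum_{p\in K,\,q\in S}g(p)H_{K\cup\cN}(p,q)\psi^+(q)\le2\sum_{p\in K,\,z\in S'}g(p)H_{K\cup S'}(p,z)U(z).$$
Now $\sum_{z\in S'}H_{K\cup S'}(p,z)P_z(\tau_K=\infty)=\pi_K(p)$, and $P_z(\tau_K=\infty)\ge c$ on $S'$. So it suffices to prove that $\E U(z)\le CN^{-(d-2)/2}$ for $z\in S'$.

If $z\in\cN$, then $U(z)=0$. Otherwise $U(z)\le\E[\psi(z)\mid\F_\cN]$. If we go on to reveal the positive clusters of $K\cup S$ in $B(4N)$, what remains is a centered field. Therefore
\begin{equation}\label{eq-two}
\E U(z)\le\E[\psi(z);z\leftrightarrow K]+\E[\psi(z);z\leftrightarrow S,\ z\not\leftrightarrow K].
\end{equation}
Conditioning on the compact set $\cC(K,\psi)$ shows that the first term equals $\E\psi(z)$. This function of $z$ is positive and harmonic off $K$, and its integral against $\pi_{B(2N)}$ is $m$. By Harnack's inequality it is at most $CmN^{2-d}\le CN^{-(d-2)/2}$ on $S'$.

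Given $\cC(K,\psi)$, the field outside it has zero boundary values. By Theorem~\ref{thm-iso}(a), its absolute value is stochastically dominated by $|\phi|$. By this and the symmetry of signs, the second term in \eqref{eq-two} is at most $\E[\phi(z);z\leftrightarrow S]$, where the connection now refers to $\phi$. Let $p(s)=\P(z\leftrightarrow S\mid\phi(z)=s)$ for $s>0$. Theorem~\ref{thm-iso}(a), applied to the set $\{z\}$, gives $p(s)=1-\E e^{-s^2\Xi}$. Here $\Xi$ is half the measure of the excursions from $z$ that meet $S$ or a loop cluster meeting $S$. Thus $p$ is increasing and $p(s)\le(1+s^2)p(1)$. Consequently
$$\E[\phi(z);z\leftrightarrow S]\le Cp(1)\le C\P(z\leftrightarrow S)\le CN^{-(d-2)/2}$$
by Theorem~\ref{thm-arm}.
\end{proof}

Let $A=256$ and $T=A^J$, where $J\ge0$ is an integer. For $u\ge1$ and $0\le j\le J$ put
$$T_j=A^{-j}T,\qquad a_j=Au(j+1)^{1/4}T_j^{-1/2},$$
and adopt the convention $K(T_{J+1})=\emptyset$. The $a_j$ increase with $j$, and $\sum_{i\ge j}a_iT_i\le Ca_jT_j$. Let $\mathcal G$ be the event that $Z(T_j)\le u(j+1)^{1/4}\sqrt{T_j}$ for all $0\le j\le J$. By Proposition~\ref{prop-height}, $\P(\mathcal G)\to1$ as $u\to\infty$, uniformly in $J$. On $\mathcal G$ we have
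\begin{equation}\label{eq-stage}
\phi\ge-a_j\quad\text{on }K(T_j)\setminus K(T_{j+1}).
\end{equation}
Hence $\int\phi^-d\pi_{K(T_j)}\le\sum_{i\ge j}a_i\cp K(T_i)\le Ca_jT_j$. Since $\int\phi^+d\pi_K=M_K+\int\phi^-d\pi_K$, there is $C_1$ such that on $\mathcal G$,
\begin{equation}\label{eq-mass}
\int(\phi+a)^+d\pi_{K(T_j)}\le C_1(a_j+a)T_j\quad\text{for all }a\ge0.
\end{equation}

\begin{prop}\label{prop-diam}
For every $\varepsilon>0$ there is $R\ge1$ such that $\P\big(K(T)\not\subset B(x,RT^{1/(d-2)})\big)\le\varepsilon$ for all $T=A^J$.
\end{prop}
\begin{proof}
Fix $u$ with $\P(\mathcal G^c)\le\varepsilon/2$, and let $N_j=4^{-j}RT^{1/(d-2)}$. Since $A^{1/3}>4$, all $N_j$ are at least $1$. For $0\le j<J$, let $E_j\in\F_{K(T_j)}$ be the event that
$$K(T_{j+1})\subset B(x,N_{j+1}),\qquad K(T_j)\not\subset B(x,N_j),\qquad \int(\phi+2a_j)^+d\pi_{K(T_{j+1})}\le3C_1a_jT_j,$$
and that \eqref{eq-stage} holds for this $j$. If $\mathcal G$ occurs and $K(T)\not\subset B(x,N_0)$, then some $E_j$ occurs, by \eqref{eq-stage} and \eqref{eq-mass}.

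Put $s=2a_j$. On $E_j$, the set $K(T_{j+1})$ is connected to $\partial B(x,N_j)$ in $\{\phi+s>0\}$. Under $\P_{-s}$ the field $\phi+s$ is a GFF. Conditioning on $\F_{K(T_{j+1})}$ and applying Lemma~\ref{lem-exit}, we find
$$\P_{-s}(E_j)\le Ca_jT_jN_{j+1}^{-(d-2)/2}\le Cu(j+1)^{1/4}2^{-j}R^{-1/2},$$
because $A^{-1/2}4^{(d-2)/2}\le1/2$. By Lemma~\ref{lem-mart}, the density \eqref{eq-CM} on $\F_{K(T_j)}$, with $a=s$, has second moment at most $\exp(2ds^2T_j)\le\exp(Cu^2\sqrt{j+1})$ under $\P_{-s}$. The Cauchy--Schwarz inequality gives
$$\sum_j\P(E_j)\le CR^{-1/4}\sum_{j\ge0}\big(u(j+1)^{1/4}2^{-j}\big)^{1/2}e^{Cu^2\sqrt{j+1}}.$$
The series converges, so the right side is at most $\varepsilon/2$ for large $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-low}}

Fix $x,y\in\Z^d$ and $\varepsilon>0$, and let $\mathcal M=\{V^x_\infty\cap V^y_\infty\ne\emptyset\}$. For $T=A^J$ put $K=K^x(T)\cup K^y(T)$. We will find $\kappa>0$ such that for all large $J$,
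\begin{equation}\label{eq-goal}
\P\big(\P(\mathcal M\mid\F_K)\ge\kappa\big)\ge1-\varepsilon.
\end{equation}
The $\sigma$-fields $\F_K$ increase with $J$, and $\mathcal M$ is measurable with respect to their limit. So $\P(\mathcal M\mid\F_K)\to\1_{\mathcal M}$ almost surely, and \eqref{eq-goal} gives $\P(\mathcal M)\ge1-\varepsilon$. As $x$, $y$ and $\varepsilon$ are arbitrary, the theorem follows. We prove \eqref{eq-goal} in three steps.

\medskip
\noindent{\bf Step 1: a typical pair of invasions.} For an integer $j\ge1$, let $O=K^x(T_j)\cup K^y(T_j)$ be the old part of $K$. By Propositions~\ref{prop-height} and \ref{prop-diam} we can choose $u$ and $R$, independently of $j$, so that the following holds for each fixed $j$ and all large $J$. With probability at least $1-\varepsilon$, the event $\mathcal G$ occurs for both invasions, and
$$K\subset B(N),\qquad O\subset B(A^{-j/(d-2)}N),\qquad\text{where }N=RT^{1/(d-2)}.$$
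We will choose $\delta\in(0,1)$ depending on $R$, and then $j$ depending on $u,R,\delta$. In particular we take $j$ so large that $O\subset B(\delta N/2)$.

From now on we condition on $\F_K$ and assume the properties above, together with their consequences \eqref{eq-stage} and \eqref{eq-mass}. We may also assume that $V^x(T)\cap V^y(T)=\emptyset$, since otherwise $\mathcal M$ has occurred. Then $K^x(T)$ and $K^y(T)$ are disjoint. Put $a=2a_j$, $\psi=\phi+a$ and $g=\psi|_K$. Note that $a^2T\ge A^j$, and that $a^2T$ does not depend on $J$. By \eqref{eq-stage} and \eqref{eq-mass},
$$g\ge a/2\ \text{ on }K\setminus O,\qquad \int g^+d\pi_K\le\bar m:=4C_1aT.$$
Let $\P'=\P_{-a}(\cdot\mid\F_K)$. Under $\P'$, the field $\psi$ is a GFF with boundary values $g$ on $K$.

\medskip
\noindent{\bf Step 2: joining the invasions under $\P'$.} Let $\mathcal J$ be the event that $V^x(T)$ and $V^y(T)$ are joined by a path of edges of height greater than $-a$. We claim that $\P'(\mathcal J)\ge3/4$.

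The function $g$ can be negative on $O$, so we first show that $O$ has too little harmonic measure to matter. Let $g'=\frac a4\1_{K\setminus O}$ and $z\in\partial B(\delta N)$. We have $P_z(\tau_K<\infty)\ge cTN^{2-d}$ and $P_z(\tau_O<\infty)\le CT_j(\delta N)^{2-d}$. By \eqref{eq-stage}, the harmonic extension of $g^-$ at $z$ is at most $C(\delta N)^{2-d}\sum_{i\ge j}a_iT_i\le CaT_j(\delta N)^{2-d}$. So the harmonic extension of $g-g'$ at $z$ is at least
$$aTN^{2-d}\big(c-CA^{-j}\delta^{2-d}\big),$$
which is positive for large $j$. By the maximum principle, this extension is nonnegative everywhere outside $B(\delta N)$. Hence $\psi\ge\psi'$ outside $B(\delta N)$, where $\psi'$ is a GFF with boundary values $g'\ge0$ on $K$.

Let $H$ be the total mass of the excursions from $K^x(T)$ to $K^y(T)$ that avoid $B(\delta N)$ and meet $K$ only at their endpoints. To bound $H$ from below, start $W$ from the measure $\pi=\pi_{K^x(T)}$. The event that $W$ hits $K^y(T)$ has mass at least $cT^2N^{2-d}$. The event that $W$ hits $B(\delta N)$ has mass $\int G\pi\,d\pi_{B(\delta N)}\le C(\delta N)^{d-2}$. Decompose a path in the first event but not the second at its last visit to $K^x(T)$ before it hits $K^y(T)$. Since $G\pi\le1$, these paths have mass at most $H$. Therefore
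$$H\ge cR^{2-d}T-C(\delta R)^{d-2}T\ge\tfrac c2R^{2-d}T$$
once $\delta$ is small.

Apply Theorem~\ref{thm-iso}(a) to $\psi'$. With probability at least $1-\exp(-ca^2H)$, one of these excursions lies in $\{\psi'>0\}$, and hence in $\{\phi>-a\}$. This probability exceeds $3/4$ for large $j$. The ends of the excursion are joined to $V^x(T)$ and $V^y(T)$ by segments of $K\setminus O$, on which $\phi\ge-a/2$. So $\mathcal J$ occurs, and the claim is proved.

\medskip
\noindent{\bf Step 3: trapping both invasions in a finite cluster.} Let $L=(12\bar m)^2$ and
$$E=\mathcal J\cap\{\cp\cC(K,\psi)-\cp K\le L\}.$$
By Step 2 and Lemma~\ref{lem-cap}, $\P'(E)\ge1/2$. The event $E_n=E\cap\{\cC(K,\psi)\subset B(n-1)\}$ is determined by the stopping set $\cC_n=\cC_n(K,\psi)$ and the field on it, and $E_n\uparrow E$. By \eqref{eq-CM}, the density of $\P(\cdot\mid\F_K)$ with respect to $\P'$ on $\F_{\cC_n}$ is
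$$\exp\Big(a\Big[\int\psi\,d\pi_{\cC_n}-\int\psi\,d\pi_K\Big]-\frac{a^2}2\big[\cp\cC_n-\cp K\big]\Big).$$
By \eqref{eq-drop}, this is at least $\exp(-a\bar m-a^2L/2)$ on $E_n$. That bound depends only on $a^2T$, and so not on $J$. Thus $\P(E\mid\F_K)\ge\kappa$ for some $\kappa>0$ independent of $J$.

It remains to check that $E\subset\mathcal M$. Let $D$ be the set of vertices joined to $V^x(T)$ by edges of height greater than $-a$. On $E$, this set is finite and meets $V^y(T)$. Since $D$ is finite, the invasion from $x$ must use an edge of height at most $-a$ after step $n(T)$. At the first such step, no higher edge leaves the invaded set, so all of $D$ has been invaded. Hence $\mathcal M$ occurs. This proves \eqref{eq-goal}. \qed

\section{Invasion in dimensions seven and higher}

Throughout this section $d\ge7$, and $T$ is large. We write $X\lesssim Y$ if $X\le C(\log T)^CY$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-c(\log T)^2}$. The intersection of $T^C$ such events again holds w.o.p. Note that $V^x(T)^+\subset B(x,T^2)$. The following hold w.o.p.\ for a given starting point $x$ and a small constant $\delta=\delta(d)>0$.
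\begin{itemize}
\item[(S1)] $|\phi(v)|\le\log T$ for every vertex $v\in B(x,T^2)$.
\item[(S2)] Every connected set of $\lceil(\log T)^2\rceil$ vertices in $B(x,T^2)$ contains a vertex $v$ with $|\phi(v)|>\delta$.
\item[(S3)] $Z(t)\le\sqrt t\log T$ for every $t\le2T$ that is a power of two.
\end{itemize}
Property (S1) is a union bound, and (S3) follows from Proposition~\ref{prop-height}. For (S2), the conditional density of $\phi(v)$ given the other vertex values is bounded, so a given set of $k$ vertices fails with probability at most $(C\delta)^k$. At most $C^k$ connected sets of size $k$ contain a given vertex. By Proposition~\ref{prop-height}, (S3) implies that $\phi(x)\ge-\log T$, and that for powers of two $t\le T$,
\begin{equation}\label{eq-dyadic}
w_n\ge-\frac{2\log T}{\sqrt t}\quad\text{for }n(t)\le n<n(2t),\qquad \phi\ge-\frac{2\log T}{\sqrt t}\quad\text{on }K(2t)\setminus K(t).
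\end{equation}

It is convenient to stop an invasion just before it crosses a negative edge. Let $\sigma(t)=\min\{n\ge n(t):w_n<0\}$, and define
$$V_*(t)=V_{\sigma(t)},\qquad K_*(t)=\cC(K(t),\phi).$$
By Lemma~\ref{lem-cap}, $K_*(t)$ is a compact stopping set. Its vertices are those joined to $V(t)$ by edges of positive height, so its vertex set is $V_*(t)$. It meets each edge leaving $V_*(t)$ in an initial segment that contains no minimizer, and $\phi\le0$ at the far end of this segment. For $t\le T$, (S3) and \eqref{eq-dyadic} give $\int\phi^-d\pi_{K(t)}\lesssim\sqrt t$, and hence $\int\phi^+d\pi_{K(t)}\lesssim\sqrt t$. So Lemma~\ref{lem-cap} yields
\begin{equation}\label{eq-closed}
\P\big(\cp V_*(t)\ge T\big)\lesssim(t/T)^{1/2}\qquad\text{for }1\le t\le T/(4d).
\end{equation}

\subsection{Counting contacts}

The next lemma is the main estimate of this section. It plays the role that tree-graph inequalities \cite{AN84} play for critical clusters.

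\begin{lemma}\label{lem-count}
Let $K^*$ be either empty or equal to $K_*^x(t')$ for some $x$ and $t'\ge1$, and let $V^*$ be its vertex set. Let $f\ge0$ be a finitely supported $\F_{K^*}$-measurable function on $\Z^d$. Consider the invasion from a vertex $y$. Then w.o.p., for all $n\le n(T)$ with $V_n\cap V^*=\emptyset$,
$$\sum_{v\in V_n}f(v)\lesssim\beta_n:=\min\Big\{\Big(\sum_{v\in V_n}Gf(v)^2\Big)^{1/2},\ \sqrt T\,\max Gf\Big\}.$$
\end{lemma}
\begin{proof}
We work on (S2) and (S3) for the invasion from $y$. Note that $\beta_n\ge\beta_0=Gf(y)$.

\medskip
\noindent{\bf Step 1: from vertices to field values.} By \eqref{eq-dyadic}, every vertex of $V(T)$ with $\phi<-\delta$ belongs to $V(C(\log T)^2)$, a set of at most $C(\log T)^6$ vertices. Let $\rho=C(\log T)^6$ with $C$ large. By (S2), each vertex of $V_n$ is then within distance $\rho$ either of $y$ or of a vertex of $V_n$ with $\phi>\delta$. Put $\bar f(z)=\sum_{|z'-z|\le\rho}f(z')$. Then $G\bar f\lesssim Gf$, and
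\begin{equation}\label{eq-smear}
\sum_{v\in V_n}f(v)\le\bar f(y)+\delta^{-1}\sum_{v\in V_n}\bar f(v)\phi^+(v).
\end{equation}
Also $\bar f(y)\le CG\bar f(y)\lesssim\beta_n$, so it remains to bound the last sum.

\medskip
\noindent{\bf Step 2: the harmonic average.} Since $V_n\cap V^*=\emptyset$, the sets $K_n$ and $K^*$ are disjoint. Define a measure on $K_n$ by
$$\nu_n=\sum_z\bar f(z)P_z\big(W_{\tau_{K_n}}\in\cdot\,;\ \tau_{K_n}<\tau_{K^*}\big).$$
For the function $\bar f$ and the stopping set $K^*\cup K_n$, the quantities in Lemma~\ref{lem-mart} are
$$X_n=\int(\phi-\h_{K^*})\,d\nu_n,\qquad Q_n=\int G_{K^*}\bar f\,d\nu_n\le\int G\bar f\,d\nu_n.$$
A Brownian motion started in $K_n$ can enter $K^*$ only at a point where $\phi\le0$. So $\h_{K^*}\le0$ on $K_n$. Moreover $\nu_n(\{v\})\ge\bar f(v)$ for $v\in V_n$. Therefore
\begin{equation}\label{eq-split}
\sum_{v\in V_n}\bar f(v)\phi^+(v)\le X_n+\int\phi^-d\nu_n.
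\end{equation}
For any finite $U\subset\Z^d$, \eqref{eq-plus} gives
\begin{equation}\label{eq-nu}
\nu_n(U^+)\le2d\sum_z\bar f(z)P_z(\tau_U<\infty)=2d\sum_{v\in U}\pi_U(v)G\bar f(v).
\end{equation}

We first bound $X_n$. The function $G\bar f$ is superharmonic, so it is at most $2d\,G\bar f(v)$ on $\{v\}^+$. Using \eqref{eq-nu} with $U=\{v\}$ for each $v\in V_n$, we get $Q_n\le C\sum_{v\in V_n}G\bar f(v)^2$. Using it with $U=V_n$, we get $Q_n\le CT(\max G\bar f)^2$. Thus $Q_n\lesssim\beta_n^2$. On $B(y,T^2)$ we have $Gf\le T^CGf(y)$, so $\beta_n\le T^C\beta_0$. Apply \eqref{eq-max} with $u=\log T$ to the $O(\log T)$ values $q=4^i\beta_0^2$ in the relevant range. It follows that w.o.p.\ $X_n\lesssim\beta_n$ for all the $n$ under consideration.

Next we bound the negative part. Let $t\le T$ be a power of two, and put $U=V(2t)\cap V_n$. Then $K(2t)\cap K_n\subset U^+$ and $\cp U\le4dt$. Also $\sum_v\pi_U(v)^2\le2d\cp U$. We estimate the right side of \eqref{eq-nu} in two ways, by the Cauchy--Schwarz inequality and by $\max G\bar f$. This gives $\nu_n(K(2t))\lesssim\sqrt t\,\beta_n$. By \eqref{eq-dyadic}, the set $K(2t)\setminus K(t)$ therefore contributes $\lesssim\beta_n$ to $\int\phi^-d\nu_n$. The point $y$ contributes $\lesssim Gf(y)\le\beta_n$. Summing over the $O(\log T)$ values of $t$, we get $\int\phi^-d\nu_n\lesssim\beta_n$. Together with \eqref{eq-smear} and \eqref{eq-split}, this proves the lemma.
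\end{proof}

\begin{lemma}\label{lem-volume}
W.o.p., $|V^x(T)\cap B(z,r)|\lesssim\min\{r^4,\sqrt T\,r^2\}$ for all $z\in\Z^d$ and $r\ge1$.
\end{lemma}
\begin{proof}
It suffices to consider $z\in B(x,T^2)$ and powers of two $r\le4T^2$. Apply Lemma~\ref{lem-count} with $K^*=\emptyset$ to each $f=\1_{B(z,r)}$, for which $Gf(v)\le Cr^d(r+|v-z|)^{2-d}$. The second term in $\beta_n$ gives the bound $\sqrt T\,r^2$. Let $\Gamma=\max_{z,r}r^{-4}|V^x(T)\cap B(z,r)|$, which is finite. Summing over dyadic shells around $z$, we find
$$\sum_{v\in V^x(T)}Gf(v)^2\le C\Gamma r^{2d}\sum_{i\ge0}(2^ir)^{8-2d}\le C\Gamma r^8.$$
So the first term in $\beta_n$ gives $\Gamma\lesssim\sqrt\Gamma$, that is, $\Gamma\lesssim1$.
\end{proof}

\begin{prop}\label{prop-contact}
Let $V^*=V_*^x(t')$ for some $t'\ge1$. Then w.o.p.\ the following holds. If $\cp V^*<T$, $n\le n^y(T)$ and $V^y_n\cap V^*=\emptyset$, then the number of vertices of $V^y_n$ adjacent to $V^*$ is $\lesssim T^{3/8}$.
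\end{prop}
\begin{proof}
If $\cp V^*<T$, then $V^*\subset V^x(T)$, and Lemma~\ref{lem-volume} applies to $V^*$. Let $f_1$ be the indicator of the vertices adjacent to $V^*$, and let $f_2=\1_{B(y,T^2)}Gf_1$. Both functions are $\F_{K_*^x(t')}$-measurable. Recall that $\sum_zG(v,z)G(z,v')\le C(1+|v-v'|)^{4-d}$. Summing over powers of two $r$ and using $d\ge7$, we obtain
$$\max Gf_1\lesssim\sum_rr^4r^{2-d}\lesssim1,\qquad \max Gf_2\lesssim\sum_r\min\{r^4,\sqrt T\,r^2\}\,r^{4-d}\lesssim T^{1/4}.$$
Lemma~\ref{lem-count} for $f_2$ gives $\sum_{V^y_n}Gf_1\lesssim T^{3/4}$, and hence $\sum_{V^y_n}(Gf_1)^2\lesssim T^{3/4}$. Lemma~\ref{lem-count} for $f_1$ then gives $\sum_{V^y_n}f_1\lesssim T^{3/8}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-high}}

We first show that a contact is rarely used.

\begin{prop}\label{prop-enter}
Let $V^*=V_*^x(t')$ for some $t'\ge1$, and let $1\le t\le T$. Let $E$ be the event that $\cp V^*<T$ and that, for some $n$ with $n^y(t)\le n<n^y(T)$, the set $V^y_n$ is disjoint from $V^*$ and $V^y_{n+1}$ is not. Then $\P(E)\lesssim t^{-1/2}T^{3/8}$.
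\end{prop}
\begin{proof}
Given the values of $\phi$ at the vertices, the heights are independent. By the reflection principle, the height of $e=\{v,v'\}$ has distribution function
$$F_e(s)=\exp\big(-2(\phi(v)-s)^+(\phi(v')-s)^+\big).$$
Let $\mathcal H$ be the $\sigma$-field generated by the vertex values, the set $V^*$, and the heights of all edges that do not leave $V^*$. We claim that, given $\mathcal H$, each edge $e$ leaving $V^*$ has height distributed as $F_e$ conditioned to lie below some $\mathcal H$-measurable number $\ell_e\le0$.

To see this, fix a finite connected set $U\ni x$ and run the invasion from $x$ using only the edges inside $U$. Let $w'_0,\dots,w'_{|U|-2}$ be the heights it uses. For an edge $e$ leaving $U$, let $\ell_e$ be the minimum of $0$ and of all $w'_k$ such that the endpoint of $e$ in $U$ is among the first $k+1$ invaded vertices. Then $\{V^*=U\}$ is the intersection of an event that depends only on the edges inside $U$ with the events $\{w(e)<\ell_e\}$. This proves the claim.

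Put $a=3t^{-1/2}\log T$. Suppose that $\cp V^*<T$ and that (S1) holds for $x$; both conditions are $\mathcal H$-measurable. Then for each edge $e=\{v,v'\}$ leaving $V^*$,
\begin{equation}\label{eq-hazard}
\P(w(e)\ge-a\mid\mathcal H)\le1-\frac{F_e(-a)}{F_e(0)}\le2a\big(\phi^+(v)+\phi^+(v')+a\big)\lesssim t^{-1/2}.
\end{equation}

On $E$ we have $y\notin V^*$. Run the invasion from $y$ in the graph $\Z^d\setminus V^*$. List the edges from its vertices to $V^*$ in order of appearance, breaking ties by a fixed rule. This list is $\mathcal H$-measurable. The true invasion from $y$ agrees with this one until it enters $V^*$. By Proposition~\ref{prop-contact} and \eqref{eq-dyadic}, the following holds on $E$, apart from an event of probability $Ce^{-c(\log T)^2}$: the edge of entry is among the first $C(\log T)^CT^{3/8}$ edges of the list, and its height is at least $-a$. A union bound with \eqref{eq-hazard} completes the proof.
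\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-high}]
We may assume that $|x-y|$ is large. Put
$$t_0=|x-y|^{1/4},\qquad t_{k+1}=t_k^{21/20},\qquad \mathcal X_k=V_*^x(t_k),\qquad \mathcal Y_k=V_*^y(t_k).$$
The sets $\mathcal X_k$ and $\mathcal Y_k$ increase to $V^x_\infty$ and $V^y_\infty$. By \eqref{eq-closed}, outside an event of probability $C\sum_kt_k^{-1/50}$ we have
\begin{equation}\label{eq-allk}
\cp\mathcal X_k<t_{k+1}\quad\text{and}\quad\cp\mathcal Y_k<t_{k+1}\qquad\text{for all }k\ge0.
\end{equation}
Assume \eqref{eq-allk}. Then $\mathcal X_0\subset B(x,t_1^2)$ and $\mathcal Y_0\subset B(y,t_1^2)$ are disjoint. If the two invasions meet, there is therefore a $k$ with $\mathcal X_k\cap\mathcal Y_k=\emptyset$ and $\mathcal X_{k+1}\cap\mathcal Y_{k+1}\ne\emptyset$. There are two cases.
\begin{itemize}
\item If $\mathcal X_{k+1}$ meets $\mathcal Y_k$, then the invasion from $x$ first enters $\mathcal Y_k$ at a step $n\to n+1$ with $n^x(t_k)\le n<n^x(t_{k+2})$.
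\item Otherwise, the invasion from $y$ first enters $\mathcal X_{k+1}$ at a step $n\to n+1$ with $n^y(t_k)\le n<n^y(t_{k+2})$.
\end{itemize}
Proposition~\ref{prop-enter} applies to each case, with $t=t_k$ and $T=t_{k+2}$. Since $\frac38(\frac{21}{20})^2<0.42$, each case has probability at most $Ct_k^{-1/50}$. Summing over $k$ gives
$$\P(V^x_\infty\cap V^y_\infty\ne\emptyset)\le Ct_0^{-1/50}=C|x-y|^{-1/200}.$$
Finally, fix an integer $i$ and choose $i$ vertices far from one another. They lie in different trees with probability arbitrarily close to one. So $\mathfrak F$ almost surely has at least $i$ trees, for every $i$.
\end{proof}

\end{document}
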